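# The product condition does not imply cutoff on cubic Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a birth-and-death chain, the eigenvalues determine the fastest strong stationary time, and cutoff is equivalent to the product condition $t_{\rm rel}=o(t_{\rm mix})$. This equivalence has been conjectured to extend to vertex-transitive graphs. We disprove it in degree three. We construct cubic Cayley graphs that satisfy the product condition but have no cutoff, and not even pre-cutoff, in total variation or in separation. We identify their limiting profile exactly. In the positive direction, we prove the cutoff conjecture for transitive expanders whenever an abelian group of automorphisms has all its orbits of size $n^{1-o(1)}$.

## 1. Introduction

Let $P$ be the kernel of lazy simple random walk on a finite connected regular graph, with uniform law $\pi$ and second eigenvalue $\lambda_2$. Put
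$$d(t)=\max_x\|P^t(x,\cdot)-\pi\|_{\rm TV},\qquad \operatorname{sep}(t)=\max_{x,y}\Big(1-\frac{P^t(x,y)}{\pi(y)}\Big).$$
Both functions are nonincreasing, and $d\le\operatorname{sep}$. Let $t_{\rm mix}(\varepsilon)=\min\{t:d(t)\le\varepsilon\}$, $t_{\rm mix}=t_{\rm mix}(1/4)$ and $t_{\rm rel}=1/(1-\lambda_2)$.

A sequence of walks has *cutoff* if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1/2)$. It has *pre-cutoff* if the limit superior of this ratio is bounded uniformly in $\varepsilon$. The same definitions apply to separation. The *product condition* is $t_{\rm mix}/t_{\rm rel}\to\infty$.

### Previous results

For a continuous-time birth-and-death chain started at an endpoint, a fastest strong stationary time $T$ is distributed as a sum of independent exponentials whose rates are the nonzero eigenvalues of minus the generator. Fill [9] explained this by a sample-path construction. It gives $\operatorname{Var}T\le t_{\rm rel}\,\mathbb ET$, which is how Diaconis and Saloff-Coste [6] proved that the product condition characterizes separation cutoff for these chains.

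Peres proposed in 2004 that the product condition should characterize cutoff much more widely. In total variation this is known for birth-and-death chains [7], trees [4] and non-negatively curved diffusions [22]. It is also known for abelian Cayley graphs of degree $O(\log|G|)$ [5], and for nilpotent groups under a degree condition [10].

It is false in general, by examples of Aldous and Pak (see [13, Chapter 18]). The strongest counterexamples I know of are of two kinds.

- **Bounded degree, not transitive.** Lubetzky and Sly [16] constructed cubic expanders without cutoff. Hermon and Peres [11] constructed bounded-degree graphs with the product condition and no pre-cutoff.
- **Transitive, unbounded degree.** Blachar, Hermon and Salez [5] constructed abelian Cayley graphs with the product condition and no cutoff, whose degrees exceed $\log|G|$ by an arbitrarily slowly diverging factor.

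The first kind relies on special starting vertices, and the second on a rarely used family of generators. A transitive graph of bounded degree has neither. Münch and Salez [17] describe the product condition as "conjecturally also sufficient, at least for vertex-transitive graphs", and characterizing cutoff on these graphs is Problem 2.2 of [23].

The best-known special case is the conjecture that all transitive expanders of bounded degree have cutoff [13, Question 5], [15], [21]. It is known under strong additional expansion hypotheses, notably for Ramanujan graphs [14]; see also [24].

### New results

Let $\tau$ be the first time at which the range (maximum minus minimum) of a standard Brownian motion equals $1$. Put $\Phi(s)=\mathbb P(\tau>s)$. On $(0,\infty)$ this function is continuous and decreases strictly from $1$ to $0$ (see [8, 12]).

**Theorem 1.** *There are finite 3-regular Cayley graphs $\Gamma_k$ and integers $L_k$, $k\ge5$, such that lazy simple random walk on $\Gamma_k$ satisfies*
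$$L_k^2/7\le t_{\rm rel}\le768\,L_k^2$$
*and, for every $s>0$,*
$$\lim_{k\to\infty}d\big(\lfloor3k^2L_k^2s\rfloor\big)=\lim_{k\to\infty}\operatorname{sep}\big(\lfloor3k^2L_k^2s\rfloor\big)=\Phi(s).$$
*Thus $t_{\rm mix}/t_{\rm rel}\asymp k^2\to\infty$, but there is no pre-cutoff in either distance.*

The last sentence follows because $t_{\rm mix}(\varepsilon)\sim3k^2L_k^2\,\Phi^{-1}(\varepsilon)$, and likewise for separation.

A fastest strong stationary time $T_k$ on $\Gamma_k$ has tail $\operatorname{sep}(t)$ [1], so $T_k/(3k^2L_k^2)$ converges in law to $\tau$. Since $\mathbb Ee^{-\lambda\tau}=\cosh^{-2}\sqrt{\lambda/2}$ [12], the limit is a sum of independent exponentials, as in [9]. Here, however, the leading rates are of order $(kL_k)^{-2}$, far below the spectral gap.

Our second result shows that a stronger spectral hypothesis does force cutoff when there is a large abelian symmetry group.

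**Theorem 2.** *Let $\Gamma$ be a connected $\Delta$-regular graph on $n$ vertices. Suppose an abelian group acts on $\Gamma$ by automorphisms, with every orbit of size at least $n/\kappa$. For $\varepsilon\in(0,1/2)$ put*
$$t_0=\max\{1,t_{\rm mix}(1-\varepsilon)\},\qquad m=\lceil t_{\rm rel}\log(4\kappa t_0/\varepsilon)\rceil.$$
*Then, with $C_\varepsilon$ depending only on $\varepsilon$,*
$$t_{\rm mix}(\varepsilon)-t_{\rm mix}(1-\varepsilon)\le C_\varepsilon\,t_{\rm rel}\log(\Delta+1)\sqrt{m(t_0+m)}.$$
*In particular, if $\Delta$ and $t_{\rm rel}$ are bounded, $n\to\infty$ and $\kappa=n^{o(1)}$, there is cutoff, with window $O\big(\sqrt{\log n\,(\log\kappa+\log\log n)}\big)$.*

So the transitive expander conjecture holds for all groups with an abelian subgroup of index $|G|^{o(1)}$, for every bounded expanding generating set. Examples are the Alon–Lubotzky–Wigderson expanders on $\mathbb F_2^{p+1}\rtimes\mathrm{SL}_2(\mathbb F_p)$ [2]. The groups in Theorem 1 also have abelian subgroups of index $|G|^{o(1)}$. Within this one class, expansion implies cutoff and the product condition does not.

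### Idea and credits

A lamplighter walks on a cycle of length $L$, and each site carries a copy of a finite group $F$. We design $F$ with two properties.

1. Four suitably ordered randomizations make an element of $F$ exactly uniform. This gives $t_{\rm rel}=O(L^2)$.
2. In the order in which the lamplighter actually performs them, they produce a uniform element only when its path, lifted to $\mathbb Z$, has range about $kL$.

Mixing is then governed by a winding number that the spectral gap does not detect.

The link between lamplighter mixing and covering is classical [19], and the covered sets below are versions of the inverted orbits of [3]. The reduction to two generators is a commutator trick in the style of B. H. and H. Neumann [18]. The last step in the proof of Theorem 2 is Salez's varentropy argument [20]. Section 5 can be read independently of Sections 2–4.

## 2. The group $F$

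Fix $k\ge5$. Let $Q=\mathrm{GL}_3(\mathbb F_2)$, the simple group of order $168$, and let $K=Q^k$. Define
$$\Omega=\{(u,v):u,v\text{ are functions }K\to\{1,\dots,k\}\},\qquad N=(\mathbb F_2^3)^{|\Omega|},\qquad M=N^\Omega.$$
An element $\lambda\in M$ is a configuration of $N$-valued *lamps* indexed by $\Omega$.

The group $K\times K$ acts on $\Omega$ by $(x,y)(u,v)=(u(x^{-1}\cdot),v(y^{-1}\cdot))$, and so permutes the lamps. The group $Q$ acts on every copy of $\mathbb F_2^3$ in the standard way. These actions commute. Set
$$F=M\rtimes(K\times K\times Q).$$

For $e\in\{0,1\}$, let $M_e\le M$ consist of the configurations supported on
$$B_e=\{(u,v):v(1_K)\ne u(1_K)+e\}.$$
Then $B_0\cup B_1=\Omega$, and
$$(x,y)B_e=\{(u,v):v(y)\ne u(x)+e\}.\tag{1}$$

Define subgroups $S_z\le F$ for $z\in\mathbb Z$, with period $6$:

| $z \bmod 6$ | $0$ | $1,2$ | $3$ | $4,5$ |
|---|---|---|---|---|
| $S_z$ | first factor $K$ | $M_0\rtimes Q$ | second factor $K$ | $M_1\rtimes Q$ |

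Each $S_z$ is generated by involutions. Each is also perfect, because $Q$ is perfect and $M_e$ is a direct sum of nontrivial irreducible $Q$-modules.

Let $U_z$ be the uniform law on $S_z$. Since $M_0+M_1=M$, the law $U_1*U_4$ is uniform on $M\rtimes Q$. Hence
$$U_1*U_4*U_0*U_3\text{ is uniform on }F.\tag{2}$$

Let $F_0\subset F$ be the set of elements with at least one lamp equal to zero. Then
$$|F_0|/|F|\le|\Omega|\,8^{-|\Omega|}.\tag{3}$$

**Lemma 3.** *Let $z_1,\dots,z_\sigma$ be integers with $|z_{i+1}-z_i|=1$, and put $\rho=\max z_i-\min z_i$. Let $g_i\in S_{z_i}$ be independent, each either uniform on $S_{z_i}$ or deterministic. Put $g=g_1\cdots g_\sigma$.*

*(a) If $\rho\ge6k+6$ and at most one $g_i$ is deterministic, then $g$ is uniform on $F$.*

*(b) If $\rho\le6k-18$ and $g_1,\dots,g_{\sigma-1}$ are uniform, then $\mathbb P(g\in F_0)\ge1-\sigma^2/|K|$.*

*Proof.* Write $g_i=(\lambda_i,q_i)$ with $\lambda_i\in M$ and $q_i\in K\times K\times Q$. The lamp configuration of $g$ is
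$$\lambda=\sum_i(q_1\cdots q_{i-1})\lambda_i.\tag{4}$$
Let $(x_i,y_i)$ be the $K\times K$ component of $q_1\cdots q_i$. The value $x_i$ changes only when $z_i\equiv0$, and $y_i$ only when $z_i\equiv3\pmod6$. Call the other indices *lamp steps*. Only lamp steps contribute to (4).

Put $\alpha(z)=\lfloor z/6\rfloor$ and $\beta(z)=\lfloor(z+3)/6\rfloor$. Then $\beta(z)-\alpha(z)$ is $0$ for $z\equiv1,2$ and $1$ for $z\equiv4,5$. By (1), the term of (4) from a lamp step $i$ is supported on the complement of
$$C_i=\{(u,v):u(x_i)-\alpha(z_i)=v(y_i)-\beta(z_i)\}.$$
Given all the $q_j$, the terms of (4) are independent. If $g_i$ is uniform, the $i$th term is conditionally uniform on $N^{\Omega\setminus C_i}$.

**(a)** Call a lamp step *good* if $g_i$ is uniform. We claim that, whatever the values of the $q_j$, no $(u,v)$ lies in $C_i$ for all good $i$.

Suppose that one does. For good $i$ put
$$c_i=u(x_i)-\alpha(z_i)=v(y_i)-\beta(z_i).$$
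Let $i<i'$ be consecutive good steps. Between them the path cannot visit both residues $0$ and $3$, because travelling between these takes at least two lamp steps, one of which would be good. If it avoids residue $0$, then $x_i=x_{i'}$ and $\alpha(z_i)=\alpha(z_{i'})$. If it avoids residue $3$, then $y_i=y_{i'}$ and $\beta(z_i)=\beta(z_{i'})$. In both cases $c_i=c_{i'}$, so all the $c_i$ are equal.

Since $\rho\ge6k+6$, the path visits both $6h+1$ and $6h+2$ for at least $k+1$ integers $h$. Each such $h$ equals $\alpha(z_i)$ for some good $i$. Thus $u$ takes at least $k+1$ values, which is impossible. This proves the claim.

It follows that $\lambda$ is uniform on $M$ given all the $q_j$. Also, each $q_j$ lies in one of the three direct factors of $K\times K\times Q$, and each factor receives at least one uniform element. So $q_1\cdots q_\sigma$ is uniform, and therefore so is $g$.

**(b)** Before step $\sigma$, every update of $x$ or $y$ gives it a fresh uniform value. With probability at least $1-\sigma^2/|K|$, no such update repeats an earlier value of the same variable. Assume this event.

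If two lamp steps have the same value of $x$, then no site of residue $0$ occurs between them, so they have the same value of $\alpha$. The same holds for $y$ and $\beta$. We may therefore prescribe, consistently over all lamp steps,
$$u(x_i)=\alpha(z_i)+c,\qquad v(y_i)=\beta(z_i)+c,\qquad c=1-\alpha(\min_j z_j).$$
These values lie between $1$ and $1+(\rho+8)/6\le k$. Extend $u$ and $v$ arbitrarily to obtain an element of $\Omega$. It lies in every $C_i$, so $\lambda(u,v)=0$. ∎

## 3. The Cayley graph and its spectral gap

List all pairs $(i,\gamma)$ with $i\in\{0,\dots,5\}$ and $\gamma$ an involution of $S_i$ as $(i_\nu,\gamma_\nu)$, $1\le\nu\le J$. Put $w=2^J$. For an integer $\ell>2w$, let $L=6\ell$ and
$$G=F^{\mathbb Z_L}\rtimes\mathbb Z_L,\qquad(f,\theta)(f',\theta')=\big(f\cdot f'(\cdot-\theta),\,\theta+\theta'\big).$$

For $g\in F$, let $\langle g\rangle_p\in F^{\mathbb Z_L}$ have entry $g$ at coordinate $-p$ and the identity elsewhere. Right multiplication of $(f,\theta)$ by $\langle g\rangle_p$ multiplies $f(\theta-p)$ on the right by $g$. Define
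$$a=(\mathbf 1,1),\qquad b=\prod_{\nu=1}^J\langle\gamma_\nu\rangle_{p_\nu},\qquad p_\nu=i_\nu\ell+2^\nu.$$
The $p_\nu$ are distinct modulo $L$, so $b$ is an involution. Our graph is the Cayley graph of $G$ with generators $a,a^{-1},b$. The step law $\mu$ of the lazy walk gives mass $1/2$ to the identity and $1/6$ to each generator.

Put $\widehat S_i=\{\langle g\rangle_{i\ell}:g\in S_i\}$ for $0\le i\le5$.

**Lemma 4.** *There is an integer $m$, depending on $k$ but not on $\ell$, such that every element of every $\widehat S_i$ is a word of length at most $m$ in $a^{\pm1},b$. In particular, $a$ and $b$ generate $G$.*

*Proof.* Let
$$b_\nu=a^{2^\nu}ba^{-2^\nu}=\prod_{\xi=1}^J\langle\gamma_\xi\rangle_{p_\xi-2^\nu}.$$
Take $\nu\ne\nu'$ with $i_\nu=i_{\nu'}=i$. A coordinate where both $b_\nu$ and $b_{\nu'}$ are nontrivial gives a relation $p_\xi-2^\nu\equiv p_{\xi'}-2^{\nu'}\pmod L$. Reducing modulo $\ell>2w$ gives $2^\xi-2^{\xi'}=2^\nu-2^{\nu'}$, which forces $(\xi,\xi')=(\nu,\nu')$. Hence
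$$[b_\nu,b_{\nu'}]=\big\langle[\gamma_\nu,\gamma_{\nu'}]\big\rangle_{i\ell}.$$
If $i_\xi=i$, conjugation by $b_\xi$ conjugates this single entry by $\gamma_\xi$. The normal closure of the commutators of a generating set of $S_i$ is $[S_i,S_i]=S_i$. So we obtain all of $\widehat S_i$, using words that do not depend on $\ell$. The last assertion follows from (2), after conjugating by powers of $a$. ∎

Put $R=m+w$ and $R'=R+m(R+1)$. From now on assume $\ell\ge4R'$. In particular $L\ge m^2$ and $L>2m$.

The subgroup $M^{\mathbb Z_L}$ is abelian and has index $L\cdot168^{(2k+1)L}$. As $k\to\infty$ this index is $|G|^{o(1)}$, as claimed in the introduction.

**Proposition 5.** *We have $L^2/7\le t_{\rm rel}\le768L^2$.*

*Proof.* All norms are $\ell^2$ norms for counting measure. Let $E_j$ average a function of $(f,\theta)$ over the coordinate $f(j)$. These orthogonal projections commute with each other. They are averages of left translations, so they also commute with $P$. Hence $P$ has an eigenbasis of functions $h$ with $E_jh\in\{0,h\}$ for all $j$.

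If $E_jh=h$ for every $j$, then $h$ depends only on $\theta$. These functions give the eigenvalues
$$1-\tfrac13\big(1-\cos(2\pi r/L)\big),\qquad r\in\mathbb Z_L.\tag{5}$$
Their gap lies between $8/(3L^2)$ and $2\pi^2/(3L^2)$. In particular $t_{\rm rel}\ge L^2/7$.

Now suppose that $E_jh=0$ for some $j$. Put
$$\eta^2=12\langle h,(I-P)h\rangle=\sum_{g\in\{a,a^{-1},b\}}\|h(\cdot\,g)-h\|^2,\qquad h_\theta=h(\cdot,\theta).$$
The term $g=a$ and Cauchy–Schwarz give $\|h_\theta-h_{\theta'}\|\le\sqrt L\,\eta$ for all $\theta,\theta'$.

Let $\Pi_i$ be the orthogonal projection that averages over right multiplication of $f(j)$ by $S_i$. By Lemma 4, $\|h(\cdot\,g)-h\|\le m\eta$ for $g\in\widehat S_i$. Restricting to $\theta=j+i\ell$ and averaging over $g$ gives $\|(I-\Pi_i)h_{j+i\ell}\|\le m\eta$. Hence, for every $\theta$,
$$\|(I-\Pi_i)h_\theta\|\le(m+\sqrt L)\eta\le2\sqrt L\,\eta.$$
By (2), $\Pi_1\Pi_4\Pi_0\Pi_3h_\theta=E_jh_\theta=0$. Telescoping gives $\|h_\theta\|\le8\sqrt L\,\eta$. Summing the squares over $\theta$, we get
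$$\|h\|^2\le768L^2\langle h,(I-P)h\rangle.\qquad∎$$

## 4. The mixing profile

We keep $k$ fixed and let $\ell\to\infty$, until the final step.

### Blocks

By Lemma 4 and laziness, $\mu^{*m}$ gives mass at least $6^{-m}$ to each element of each $\widehat S_i$. With $\delta=6^{-m}/12$, we can therefore write
$$\mu^{*m}=\delta\sum_{i=0}^5\operatorname{Unif}(\widehat S_i)+(1-6\delta)\mu_*,$$
where $\mu_*$ is a probability measure supported on words of length at most $m$.

Sample independent *blocks* $Y_1,Y_2,\dots$ from this mixture. Each has a *type* in $\{0,\dots,5,*\}$, recording the component used. The product $Y_1\cdots Y_n$ has the law of the walk at time $mn$.

Represent the $\mathbb Z_L$ component of each block by an integer in $[-m,m]$, and let $\Theta_n$ be the sum of the first $n$ of these integers. Then
$$Y_1\cdots Y_n=(f_n,\Theta_n\bmod L)$$
for some $f_n\in F^{\mathbb Z_L}$. The process $\Theta$ is a symmetric random walk with step variance $m/3$, and its law does not depend on $\ell$. Put
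$$\mathcal R_n=\max_{i\le n}\Theta_i-\min_{i\le n}\Theta_i.$$

Let $\mathcal G$ be the $\sigma$-field generated by all the types and by the values of the blocks of type $*$. The path $\Theta$ is $\mathcal G$-measurable. Given $\mathcal G$, the remaining blocks are independent. If block $n$ has type $i\neq *$, it multiplies the single coordinate $\Theta_{n-1}-i\ell$ by a uniform element of $S_i$. We say that it *refreshes* that coordinate. In particular,
$$\text{the coordinates of }f_n\text{ are independent given }\mathcal G.\tag{6}$$

### Visits

Fix a coordinate $j\in\{0,\dots,L-1\}$ and put $W_n=\Theta_n-j$. Define the disjoint *zones*
$$I_z=[z\ell-R,\,z\ell+R],\qquad z\in\mathbb Z.$$
The generator $b$ changes coordinate $j$ only when $\theta-j\equiv p_\nu$ for some $\nu$, and $\theta$ moves by at most $m$ within a block. So if $W_{n-1}\in I_z$, block $n$ multiplies coordinate $j$ by an element of $S_z$. If $W_{n-1}$ lies in no zone, the coordinate is unchanged.

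Let $T_1\ge0$ be the first time $W$ is in a zone, say $I_{z_1}$. Let $T_{i+1}$ be the first time after $T_i$ at which $W$ is in a zone other than $I_{z_i}$, say $I_{z_{i+1}}$. These times are almost surely finite. The walk cannot jump over a zone, so $|z_{i+1}-z_i|=1$.

The $i$th *visit* begins at time $T_i$ and consists of blocks $T_i+1,\dots,T_{i+1}$. Call it *bad* if none of these blocks refreshes $j$.

Suppose that $\sigma$ visits have begun by time $n$. Grouping the blocks by visits gives
$$f_n(j)=g_1\cdots g_\sigma,\qquad g_i\in S_{z_i},\tag{7}$$
where the last factor uses only blocks up to $n$. Given $\mathcal G$, these factors are independent. A factor containing a refresh is uniform on $S_{z_i}$, and any other factor is deterministic.

Every zone whose centre lies between the minimum and maximum of $W_0,\dots,W_n$ has been entered by time $n$. The centre of any entered zone lies within $R$ of that interval. So the spread $\rho=\max_{i\le\sigma}z_i-\min_{i\le\sigma}z_i$, taken to be $0$ if $\sigma=0$, satisfies
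$$\mathcal R_n/\ell-2\le\rho\le\mathcal R_n/\ell+1.\tag{8}$$

**Lemma 6.** *Put $V=1+4mn/(3\ell^2)$. There is a constant $C_k$, independent of $\ell$ and $n$, such that for each coordinate:*

1. *the expected number of visits begun by time $n$ is at most $V$;*
2. *the probability that at least one of them is bad is at most $C_kV/\ell$;*
3. *the probability that at least two of them are bad is at most $(C_kV/\ell)^2$.*

*Proof.* Each completed visit displaces $W$ by at least $\ell-2R\ge\ell/2$. By orthogonality of martingale increments,
$$\sum_i\mathbb E\big(W_{T_{i+1}\wedge n}-W_{T_i\wedge n}\big)^2\le mn/3.$$
This proves the first assertion, for any starting point of $W$.

Let $p$ be the maximum, over starting points in a zone $I_z$, of the probability of entering another zone before a refresh. With probability at least $\delta'=6^{-mR}\delta$, the walk moves straight to $z\ell$ by unit steps and then has a block of type $z\bmod6$. This gives a refresh within $R+1$ blocks.

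In any case, the walk stays within distance $R'$ of $z\ell$ during these $R+1$ blocks. If it is then outside $I_z$, it cannot cross $z\ell$ without first entering $I_z$, because $R\ge m$. By optional stopping, it reaches another zone before returning to $I_z$ with probability at most $R'/(\ell-R)$. Therefore
$$p\le(1-\delta')p+\frac{R'}{\ell-R},$$
which gives $p\le C_k/\ell$.

By the strong Markov property at the times $T_i$, the expected number of bad visits begun by time $n$ is at most $Vp$, from any starting point. Applying this bound again at the end of each bad visit shows that the expected number of pairs of such visits is at most $(Vp)^2$. ∎

### Proof of Theorem 1

Fix $s>0$, take $k>1/(3s)$, and put $t=\lfloor3k^2L^2s\rfloor$. Write $\mathcal R^{B}(s)$ for the range of Brownian motion on $[0,s]$. In both applications of Lemma 6 below, $V\le2+144k^2s$ for large $\ell$.

**Upper bound.** Let $n=\lfloor(t-kL^2)/m\rfloor$. Let $\mathcal A\in\mathcal G$ be the event that $\mathcal R_n\ge(k+2)L$ and that no coordinate has two bad visits begun by time $n$. By Lemma 6, the second requirement fails with probability at most $L(C_kV/\ell)^2$. This tends to zero as $\ell\to\infty$.

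On $\mathcal A$, (8) shows that the completed visits of every coordinate have spread at least $6k+9$. By Lemma 3(a), their product is uniform on $F$ given $\mathcal G$. The independent last factor in (7) preserves uniformity. By (6), $f_n$ is therefore uniform on $F^{\mathbb Z_L}$ given $\mathcal G$, on the event $\mathcal A$.

Run the walk for $kL^2$ further independent steps. On $\mathcal A$, the $F^{\mathbb Z_L}$ component stays uniform and independent of the $\mathbb Z_L$ component. By (5) and Fourier inversion, the latter takes each value with probability at least
$$\frac1L\Big(1-2\sum_{r\ge1}e^{-8kr^2/3}\Big)\ge\frac{1-3e^{-2k}}L.$$
Hence $\operatorname{sep}(t)\le\mathbb P(\mathcal A^c)+3e^{-2k}$. Donsker's theorem gives
$$\limsup_{\ell\to\infty}\operatorname{sep}(t)\le\mathbb P\Big(\mathcal R^B\big(s-\tfrac1{3k}\big)\le1+\tfrac2k\Big)+3e^{-2k}.\tag{9}$$

**Lower bound.** Now let $n=\lceil t/m\rceil$. Let $\mathcal B\in\mathcal G$ be the event that $\mathcal R_n\le(k-4)L$ and that coordinate $0$ has at most $k^3$ visits begun by time $n$, none of them bad. By Lemma 6 and Markov's inequality,
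$$\mathbb P(\mathcal B)\ge\mathbb P\big(\mathcal R_n\le(k-4)L\big)-V/k^3-C_kV/\ell.$$
On $\mathcal B$, (8) gives $\rho\le6k-23$. By Lemma 3(b), on this event,
$$\mathbb P\big(f_n(0)\in F_0\mid\mathcal G\big)\ge1-k^6/168^k.$$
Under $\pi$, the event $f(0)\in F_0$ has probability bounded by (3). Since $d(t)\ge d(mn)$, we obtain
$$\liminf_{\ell\to\infty}d(t)\ge\mathbb P\Big(\mathcal R^B(s)<1-\tfrac4k\Big)-\frac{2+144k^2s}{k^3}-\frac{k^6}{168^k}-|\Omega|8^{-|\Omega|}.\tag{10}$$

**Conclusion.** As $k\to\infty$, the right sides of (9) and (10) both tend to $\mathbb P(\mathcal R^B(s)<1)=\Phi(s)$. Enumerate the positive rationals. Choose $\ell_k\ge4R'$ so large that (9) and (10) hold at $\ell=\ell_k$, up to an error $1/k$, for each of the first $k$ rationals $s$ that exceeds $1/(3k)$. Put $L_k=6\ell_k$.

Since $d\le\operatorname{sep}$, both limits in Theorem 1 hold for rational $s$. Monotonicity in time and continuity of $\Phi$ extend them to all $s>0$. Proposition 5 gives the bounds on $t_{\rm rel}$. ∎

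## 5. Proof of Theorem 2

In this section $n,m,t_0$ are as in Theorem 2. Put $\delta=\varepsilon/4$ and $r=\lceil t_0/m\rceil\le t_0$. Let $A$ be the abelian group. It has at most $\kappa$ orbits $O_i$. Fix a starting vertex $o$, and choose orbit representatives $o_i$ that include $o$.

**Step 1: a representation by independent variables.** The orbit containing the walk is a reversible Markov chain, with kernel $\bar P$ and stationary law $\bar\pi(i)=\pi(O_i)\ge1/\kappa$. Its eigenvalues are eigenvalues of $P$, so
$$\Big|\frac{\bar P^m(i,j)}{\bar\pi(j)}-1\Big|\le\kappa e^{-m/t_{\rm rel}}\le\frac\delta{t_0}.\tag{11}$$

For each vertex $y\in O_j$, fix $\alpha(y)\in A$ with $y=\alpha(y)o_j$. Using a uniform variable $U$ on $[0,1]$, sample a vertex $Y(i,j,U)$ from $P^m(o_i,\cdot)$ conditioned on $O_j$. Since $A$ acts by automorphisms, the position at time $rm$ has the law of
$$\alpha_1\cdots\alpha_r\,o_{I_r},\qquad\alpha_h=\alpha\big(Y(I_{h-1},I_h,U_h)\big).\tag{12}$$
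Here $(I_h)$ is the $\bar P^m$-chain started at the orbit of $o$, and the $U_h$ are independent uniform variables.

Replace $I_1,\dots,I_r$ in (12) by independent samples from $\bar\pi$. Call the resulting vertex $X$ and its law $q$. By (11),
$$\|q-P^{rm}(o,\cdot)\|_{\rm TV}\le\delta.\tag{13}$$
The vertex $X$ is a function of the $r$ independent pairs $(I_h,U_h)$.

**Step 2: concentration of $\log q(X)$.** All the $\alpha_h$ lie in a fixed set of size at most $\kappa(\Delta+1)^m$. Put $B=\kappa^4(\Delta+1)^{4m}$. Let $X^{(h)}$ be obtained from $X$ by resampling the $h$th pair.

If $h<r$, only $\alpha_h$ and $\alpha_{h+1}$ change, say to $\alpha_h'$ and $\alpha_{h+1}'$. Because $A$ is abelian,
$$X=\alpha_h\alpha_{h+1}(\alpha'_h\alpha'_{h+1})^{-1}X^{(h)}.$$
If $h=r$, then $X$ and $X^{(h)}$ are at distance at most $2m$. In both cases, each value of $X^{(h)}$ is compatible with at most $B$ values of $X$.

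We have $\mathbb P(X=x,X^{(h)}=x')\le q(x)$. Summing over compatible pairs with $q(x)\le e^{-v}q(x')$ gives
$$\mathbb P\big(\log q(X^{(h)})-\log q(X)\ge v\big)\le Be^{-v}.$$
The Efron–Stein inequality now yields
$$\operatorname{Var}\log q(X)\le\sum_{h=1}^r\mathbb E\big(\log q(X^{(h)})-\log q(X)\big)_+^2\le r\int_0^\infty2v\min(1,Be^{-v})\,dv\le r(\log B+2)^2.$$

**Step 3: from concentration to mixing.** Put
$$u=\sqrt{r/\delta}\,(\log B+2),\qquad H=\mathbb E\log\big(nq(X)\big),\qquad E=\{x:|\log(nq(x))-H|\le u\}.$$
Chebyshev's inequality gives $q(E)\ge1-\delta$, and the definition of $E$ gives $\pi(E)\le e^{u-H}$.

Since $rm\ge t_0$, (13) gives $\|q-\pi\|_{\rm TV}\le1-\varepsilon+\delta$. Thus $\pi(E)\ge\varepsilon/2$, and so $e^H\le2e^u/\varepsilon$. It follows that $q(\cdot\mid E)$ has density at most $4e^{2u}/\varepsilon$ with respect to $\pi$. This law is within $2\delta$ of $P^{rm}(o,\cdot)$ in total variation. By $L^2$ contraction,
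$$\|P^{rm+t}(o,\cdot)-\pi\|_{\rm TV}\le\frac\varepsilon2+\varepsilon^{-1/2}e^{u-t/t_{\rm rel}}.$$
The right side is at most $\varepsilon$ once $t\ge t_{\rm rel}(u+2\log(2/\varepsilon))$. As $o$ was arbitrary,
$$t_{\rm mix}(\varepsilon)\le t_0+m+1+t_{\rm rel}\big(u+2\log(2/\varepsilon)\big).$$
Since $t_{\rm rel}\ge1$, we have $m\ge\log\kappa$, so $\log B+2=O(m\log(\Delta+1))$. Also $rm^2\le m(t_0+m)$. This proves the stated inequality.

If $\Delta$ and $t_{\rm rel}$ are bounded, then $t_0\asymp\log n$. The lower bound comes from the volume of balls, and the upper bound from the spectral gap. Hence $m=O(\log\kappa+\log\log n)$, and the window is $o(t_0)$ when $\kappa=n^{o(1)}$. ∎

## 6. What remains open

The graphs of Theorem 1 are not expanders, and $t_{\rm mix}/t_{\rm rel}$ grows very slowly with their size. The conjecture that all transitive expanders have cutoff is therefore not settled here. Theorem 1 shows that a proof must use more than transitivity, bounded degree and the product condition. Theorem 2 shows that a counterexample cannot have an abelian symmetry group with all orbits of size $n^{1-o(1)}$.
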